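# Orthogonal and symplectic Yangians from real and quaternionic general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khoroshkin and Nazarov constructed a functor from $\mathfrak{gl}_m$-modules to $Y(\mathfrak{gl}_n)$-modules that turns parabolic induction into tensor product. We extend their theorem to the Drinfeld Yangians of $\mathfrak{so}_N$ and $\mathfrak{sp}_N$. On Harish-Chandra modules of $GL_m(\mathbb R)$, of its double cover, and of $GL_m(\mathbb H)$, the new functors are exact and send simple modules to simple modules or zero. They produce every finite-dimensional simple module of these Yangians. As an application, a representation of $GL_m(\mathbb R)$ or $GL_m(\mathbb H)$ induced from several irreducible representations is irreducible exactly when all the pairwise products are.

## 1. Introduction

### Known results

For a $\mathfrak{gl}_m$-module $X$, the Yangian $Y(\mathfrak{gl}_n)$ acts on $\mathcal E_m(X)=X\otimes\Lambda(\mathbb C^m\otimes\mathbb C^n)$. The main theorem of Khoroshkin and Nazarov [KN2, Theorem 2.1] is the isomorphism
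$$\mathcal E_{m+l}(X_1\boxtimes X_2)_{\mathfrak q}\cong \mathcal E_m(X_1)\otimes\mathcal E_l^{\,m}(X_2).\tag{1}$$
Here $\boxtimes$ is parabolic induction, $\mathfrak q$ is the opposite nilradical, and the superscript is a shift of the spectral parameter. The version for symmetric powers is in [KN1].

The strongest related results that I know are the following.

- Khoroshkin and Nazarov extended (1) to twisted Yangians [KN3]. They then realized the finite-dimensional simple modules of $Y(\mathfrak{gl}_n)$ and, apart from the spinorial ones, of the twisted Yangians [KN4]. Twisted Yangians are coideal subalgebras of $Y(\mathfrak{gl}_n)$. They differ from Drinfeld's Hopf algebras $Y(\mathfrak{so}_N)$ and $Y(\mathfrak{sp}_N)$, which are treated here.
- Arakawa [A] obtained Kazhdan–Lusztig formulas for $Y(\mathfrak{gl}_n)$. Ciubotaru–Trapa [CT] and Chan–Wong [CW] constructed functors from Harish-Chandra modules to modules over graded Hecke algebras.
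- Bodish and Kalmykov [BK] identified the spinor $R$-matrix of $Y(\mathfrak{so}_{2n})$ with a dynamical Weyl group operator for the pair $O_m\subset GL_m$, and related it to intertwiners of principal series. This is the closest precedent.
- Characters of simple modules of quantum loop algebras can be computed from $(q,t)$-characters. This is due to Nakajima [Na] in simply-laced types, and was completed for the classical types by Fujita and Qin [FQ].

### What is new

Formula (1) belongs to the symmetric pair $(\mathfrak{gl}_m\oplus\mathfrak{gl}_m,\mathfrak{gl}_m)$; see Remark 3. We prove its counterpart for the pairs $(\mathfrak{gl}_M,\mathfrak{so}_M)$ and $(\mathfrak{gl}_M,\mathfrak{sp}_M)$, again for arbitrary modules. The theorem therefore holds in all four classical types.

The key fact is an additional symmetry. On the $\mathfrak{so}_M$- or $\mathfrak{sp}_M$-coinvariants of $\mathcal E_M(X)$, the action of $Y(\mathfrak{gl}_n)$ extends to the extended Yangian of $\mathfrak{so}_{2n}$ or $\mathfrak{sp}_{2n}$. There is a similar action for $\mathfrak{so}_{2n+1}$.

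The precise results are Theorems A–D in §2.3. To my knowledge all four are new. The multiplicity formula in Theorem C is independent of [Na, FQ], and its new content is the equality with multiplicities for real groups.

## 2. Setting and statements

### 2.1. Yangians

Let $\epsilon=1$ and $N\ge5$, or let $\epsilon=-1$ and $N\ge4$ be even. Put $n=\lfloor N/2\rfloor$, $\kappa=N/2-\epsilon$ and $i'=N+1-i$. Let $W$ have a basis $w_1,\dots,w_N$ and the form $(w_i,w_j)=\epsilon_i\delta_{ij'}$, where $\epsilon_i=1$ for $i\le n$ and $\epsilon_i=\epsilon$ otherwise. Let $\mathfrak a=\mathfrak{so}_N$ or $\mathfrak{sp}_N$ be the Lie algebra preserving this form.

The extended Yangian $\mathcal X$ is generated by the coefficients of series $t_{ij}(u)=\delta_{ij}+\sum_{r\geq1} t_{ij}^{(r)}u^{-r}$. The defining *RTT relation* is
$$R(u-v)\,t_1(u)\,t_2(v)=t_2(v)\,t_1(u)\,R(u-v),\qquad R(u)=1-\frac{\mathsf P}{u}+\frac{\mathsf Q}{u-\kappa},$$
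where $\mathsf P=\sum e_{ij}\otimes e_{ji}$ and $\mathsf Q=\sum\epsilon_i\epsilon_j\,e_{ij}\otimes e_{i'j'}$. The coproduct is $t_{ij}(u)\mapsto\sum_kt_{ik}(u)\otimes t_{kj}(u)$.

We use the following facts. The first three are from [AMR]; see also [GRW].

**(Y1)** The centre of $\mathcal X$ is generated by the coefficients of a group-like series. The algebra $\mathcal X$ is the tensor product of its centre and a Hopf subalgebra $\mathcal Y\supset U(\mathfrak a)$, which is Drinfeld's Yangian of $\mathfrak a$. Hence finite-dimensional simple $\mathcal X$-modules remain simple over $\mathcal Y$, and the centre acts by scalars on their tensor products.

**(Y2)** A finite-dimensional simple $\mathcal X$-module has a highest vector $\xi$, with $t_{ij}(u)\xi=0$ for $i<j$ and $t_{ii}(u)\xi=\lambda_i(u)\xi$. For $1\le i<N/2$,
$$\lambda_i(u+\kappa-i)\,\lambda_{i'}(u)=\lambda_{i+1}(u+\kappa-i)\,\lambda_{(i+1)'}(u).\tag{2}$$
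There are monic *Drinfeld polynomials* $P_1,\dots,P_n$ with $\lambda_i/\lambda_{i+1}=P_i(u+1)/P_i(u)$ for $i<n$. In types B, C and D respectively,
$$\frac{\lambda_n}{\lambda_{n+1}}=\frac{P_n(u+\frac12)}{P_n(u)},\qquad \frac{\lambda_n}{\lambda_{n+1}}=\frac{P_n(u+2)}{P_n(u)},\qquad \frac{\lambda_{n-1}}{\lambda_{n+1}}=\frac{P_n(u+1)}{P_n(u)}.$$
The highest $\mathfrak a$-weight is $\sum(\deg P_i)\omega_i$.

**(Y3)** The tuples $P=(P_i)$ classify the finite-dimensional simple $\mathcal Y$-modules $\mathcal L(P)$. The module $\mathcal L(PP')$ is a subquotient of $\mathcal L(P)\otimes\mathcal L(P')$. We call $\mathcal L(P)$ *fundamental* if $\sum\deg P_i=1$.

**(Y4)** [JLM, §3] Suppose a matrix satisfies the RTT relation for $N+2l$. Split it into blocks of sizes $l,N,l$, indexed by $+,0,-$. Then $t_{00}-t_{0+}t_{++}^{-1}t_{+0}$ satisfies the RTT relation for $N$.

### 2.2. The construction

Let $V$ have dimension $M$ and a nondegenerate form of the same symmetry $\epsilon$. Let $K$ be its isometry group and put $\mathfrak g=\mathfrak{gl}(V)$. Write $y^*$ for the adjoint of $y\in\mathfrak g$. Then $\mathfrak g=\mathfrak k\oplus\mathfrak s$, where $y^*=-y$ on $\mathfrak k$ and $y^*=y$ on $\mathfrak s$. Choose a basis $e_a$ of $V$, with matrix units $E_{ab}$.

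The product form on $V\otimes W$ is symmetric. Let $C$ be its Clifford algebra, with relations $xy+yx=(x,y)$, and let $C^0$ be the even part. Put $x_{ai}=e_a\otimes w_i$, and let $\partial_{ai}\in V\otimes W$ be the dual basis. Thus
$$x_{ai}\partial_{bj}+\partial_{bj}x_{ai}=\delta_{ab}\delta_{ij}.$$
The standard embedding $\mathfrak{so}(V\otimes W)\to C^0$ gives commuting homomorphisms $\sigma:\mathfrak k\to C^0$ and $\mathfrak a\to C^0$. Explicitly,
$$\sigma(E_{ab}-E_{ab}^*)=\sum_kx_{ak}\partial_{bk}-\tfrac N2\delta_{ab},\qquad F_{ij}=\sum_ax_{ai}\partial_{aj}-\tfrac M2\delta_{ij},\tag{3}$$
where $F_{ij}$ is the image of $e_{ij}-\epsilon_i\epsilon_je_{j'i'}$. Both formulas are checked by taking commutators with $V\otimes W$.

**The spin module.** Let $W^+$ be the span of $w_1,\dots,w_n$. For even $N$ put $S=\Lambda(V\otimes W^+)$. For odd $N$ put $S=\Lambda(V\otimes W^+)\otimes\Sigma$, where $\Sigma$ is a simple module over the Clifford algebra of $V$. For $i\le n$, the elements $x_{ai}$ and $\partial_{ai}$ act by exterior multiplication and contraction. For odd $N$, the element $v\otimes w_{n+1}$ acts by $(-1)^{\deg}\otimes v$. Then $\operatorname{End}S=C$ if $MN$ is even, and $\operatorname{End}S=C^0$ if $MN$ is odd.

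**The operators.** Put $A=U(\mathfrak g)\otimes C$, and embed $\mathfrak k$ in $A$ by $y\mapsto y\otimes1+1\otimes\sigma(y)$. For any $\mathfrak g$-module $X$, the algebra $H=A^K/(\mathfrak kA)^K$ acts on the coinvariants
$$\mathcal F(X)=(X\otimes S)_{\mathfrak k}.$$
Let $E'$ be the matrix with entries $E'_{ab}=E_{ba}\in U(\mathfrak g)$. Define
$$\Omega(u)=\Big(u-\tfrac{M-1}2-E'\Big)^{-1},\qquad T_{ij}(u)=\delta_{ij}+\sum_{a,b}\Omega_{ab}(u)\otimes x_{ai}\partial_{bj}.$$
The coefficients of $T_{ij}(u)$ are independent of the basis $e_a$ and lie in $A^K$. For $N=2n$ we have $X\otimes S=\mathcal E_M(X)$. The entries with $i,j\le n$ are then the operators of [KN2], up to a shift of $u$.

Twisting $X$ by the character $s\cdot\operatorname{tr}$ replaces $T(u)$ by $T(u-s)$.

**Induction.** An orthogonal decomposition $V=V_1\perp\dots\perp V_r$ gives a block upper triangular subalgebra $\mathfrak p=\mathfrak l\oplus\mathfrak n$. Let $\rho$ be half the trace of $\mathfrak l$ on $\mathfrak n$. A subscript $k$ marks objects attached to $V_k$, and $\mathfrak k_L=\bigoplus\mathfrak k_k$. For $r=2$ put
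$$X_1\circ X_2=U(\mathfrak g)\otimes_{U(\mathfrak p)}(X_1\otimes X_2\otimes\mathbb C_{-\rho}).$$

**Real groups.** Let $G_M$ be the following group, with complexified maximal compact subgroup $\tilde K$.

| Type | $\mathfrak a$ | $G_M$ | $\tilde K$ |
|---|---|---|---|
| B | $\mathfrak{so}_{2n+1}$ | double cover of $GL_M(\mathbb R)$ | $\mathrm{Pin}(V)$ |
| C | $\mathfrak{sp}_{2n}$ | $GL_{M/2}(\mathbb H)$ | $Sp(V)$ |
| D | $\mathfrak{so}_{2n}$ | $GL_M(\mathbb R)$ | $O(V)$ |

The double cover is pulled back from that of $SL_{M+1}(\mathbb R)$ along $g\mapsto\operatorname{diag}(g,\det g^{-1})$. The group $\mathrm{Pin}(V)$ is generated by the vectors of square $-1$ in the Clifford algebra of $V$.

In types C and D, the group $\tilde K=K$ acts naturally on $S$. In type B, an element $g\in\tilde K$ with image $k\in K$ acts by $\Lambda(\det(k)k\otimes1)\otimes g$. It then conjugates $v\otimes w$ to $\det(k)kv\otimes w$. In all types we obtain:

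**(S)** The action of $\tilde K$ on $S$ has differential $\sigma$ and induces the natural action of $K$ on $C^0$. If $MN$ is even, a lift of $-1\in K$ induces the parity automorphism of $C$.

A *Harish-Chandra module* means an admissible $(\mathfrak g,\tilde K)$-module of finite length. For such a module $X$ put
$$\Gamma(X)=(X\otimes S)_{\tilde K}\cong(X\otimes S)^{\tilde K}.$$
This is a finite-dimensional quotient of the $H$-module $\mathcal F(X)$. For a Harish-Chandra module $Z$ of a Levi subgroup $L$ with $r$ blocks, put $\Gamma_L(Z)=(Z\otimes S)_{\tilde K_L}$. We write $\operatorname{Ind}Z$ for normalized parabolic induction from $L$. In types C and D we also write it as $\pi_1\times\dots\times\pi_r$.

**Discrete series.** For an integer $p\le n$ and $a\in\mathbb C$, define $D_p(a)$ as follows.

- If $p<\kappa$, it is the essentially discrete series of $G_2$ with infinitesimal character $\{a,\ a-\kappa+p\}$. In type C it has dimension $n-p+1$. In types B and D its $\mathfrak{so}_2$-weights are $\pm(N/2-p+2j)$ for $j\ge0$.
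- If $\kappa\le p\le n$, it is a character of $G_1$ with differential $a$. In type D it is $\operatorname{sgn}^p|\cdot|^a$. In type B its restriction to $\tilde K$ is inverse to the character by which $\tilde K$ acts on $S$.

In types C and D, this lists every essentially discrete series of the groups $G_M$ exactly once. We use the Langlands classification in the following form (see [BR]). The simple modules $J(\mathfrak m)$ are indexed by finite multisets $\mathfrak m$ of the $D_p(a)$. The product $I(\mathfrak m)$ of the members of $\mathfrak m$ contains $J(\mathfrak m)$ once as a composition factor. Its other factors $J(\mathfrak m')$ have the same infinitesimal character and satisfy $\mathfrak m'<\mathfrak m$ for a fixed partial order.

Call $\mathfrak m$ *allowed* if all its members have $p\ge0$. In that case define $P_{\mathfrak m}$ by
$$P_p(u)=\prod_{D_p(a)\in\mathfrak m}(u-a),\qquad 1\le p\le n.$$

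### 2.3. Results

**Theorem A.**

1. The assignment $t_{ij}(u)\mapsto T_{ij}(u)$ defines a surjective algebra homomorphism $\mathcal X\to H$. In particular, $\mathcal F(X)$ is an $\mathcal X$-module for every $\mathfrak g$-module $X$.
2. For arbitrary $\mathfrak{gl}(V_k)$-modules $X_k$, there is a natural isomorphism of $\mathcal X$-modules
$$\mathcal F(X_1\circ X_2)\cong\mathcal F(X_1)\otimes\mathcal F(X_2).$$
When $N$, $\dim V_1$ and $\dim V_2$ are all odd, the right side is to be replaced by two copies of itself.

**Theorem B.**

1. The functor $\Gamma$ is exact, and every $\mathcal X$-submodule of $\Gamma(X)$ equals $\Gamma(X')$ for a submodule $X'\subset X$. Simple modules go to simple modules or zero. Non-isomorphic simple modules of $G_M$ with nonzero images have non-isomorphic images. The same statements hold for $\Gamma_L$ and $\mathcal X^{\otimes r}$.
2. We have $\Gamma(\operatorname{Ind}Z)\cong\Gamma_L(Z)$, where $\mathcal X$ acts on the right side through the iterated coproduct. In types C and D this gives $\Gamma(\pi_1\times\dots\times\pi_r)\cong\Gamma(\pi_1)\otimes\dots\otimes\Gamma(\pi_r)$.

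**Theorem C.**

1. In types B, C and D, every tensor product of fundamental $\mathcal Y$-modules is $\Gamma(I)$ for a module $I$ induced from an essentially discrete series. Each of its composition factors is $\Gamma(J)$ for a unique composition factor $J$ of $I$, and $[\Gamma(I):\Gamma(J)]=[I:J]$. Every finite-dimensional simple $\mathcal Y$-module is $\Gamma(J)$ for a simple Harish-Chandra module $J$ of some $G_M$.
2. In types C and D, $\Gamma(J(\mathfrak m))\cong\mathcal L(P_{\mathfrak m})$ if $\mathfrak m$ is allowed, and $\Gamma(J(\mathfrak m))=0$ otherwise.

Write $[J(\mathfrak m)]=\sum c(\mathfrak m',\mathfrak m)[I(\mathfrak m')]$ in the Grothendieck group. The integers $c(\mathfrak m',\mathfrak m)$ are computed by the Kazhdan–Lusztig–Vogan algorithm [Vo]. Theorems B and C then give a character formula for all finite-dimensional simple modules of $Y(\mathfrak{sp}_{2n})$ and $Y(\mathfrak{so}_{2n})$:
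$$[\mathcal L(P_{\mathfrak m})]=\sum_{\mathfrak m'\text{ allowed}}c(\mathfrak m',\mathfrak m)\prod_{D\in\mathfrak m'}[\mathcal L(P_{\{D\}})].$$
In type B we prove C(1), but do not give the explicit matching of parameters.

**Theorem D.** Let $\mathbb D=\mathbb R$ or $\mathbb H$, and let $\pi_i$ be arbitrary simple Harish-Chandra modules of $GL_{m_i}(\mathbb D)$. Then $\pi_1\times\dots\times\pi_r$ is simple if and only if $\pi_i\times\pi_j$ is simple for all $i<j$.

For essentially discrete series $\pi_i$, this last statement is classical [SV].

## 3. Parabolic induction

In this section $T(u)$ is only a matrix of operators, and the RTT relation is not used. The next lemma adapts the computation in [KN2, §2].

**Lemma 1.** Let $X$ be a $\mathfrak g$-module. Let $T^{[k]}(u)$ be the matrix attached to $V_k$, acting on $X^{\mathfrak n}\otimes S$ through the $\mathfrak l$-module $X^{\mathfrak n}\otimes\mathbb C_\rho$. Then on $X^{\mathfrak n}\otimes S$,
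$$T(u)\equiv T^{[1]}(u)\cdots T^{[r]}(u)\pmod{\mathfrak k(X\otimes S)}.$$

*Proof.* First let $r=2$. Put $m=\dim V_1$ and $v=u-\frac{M-1}2$. Let the indices $a,b,e$ refer to $V_1$, and $c,d,f$ to $V_2$. In terms of the untwisted action on $X$, the resolvents occurring in $T^{[1]}$ and $T^{[2]}$ are
$$\alpha=(v-E_1')^{-1},\qquad\beta=(v+m-E_2')^{-1}.$$
Put $\zeta=\operatorname{tr}\alpha$. We claim that, as maps $X^{\mathfrak n}\to X$,
$$\Omega_{ab}=\alpha_{ab},\qquad\Omega_{cb}=0,\qquad\Omega_{cd}=(1+\zeta)\beta_{cd},\qquad\Omega_{ad}=\sum_{b,c}E_{cb}\,\alpha_{ab}\beta_{cd}.\tag{4}$$

It suffices to multiply the proposed matrix on the left by $v-E'$ and obtain the identity. For the columns indexed by $V_1$ this is immediate, since $E_{ac}$ kills $X^{\mathfrak n}$.

For the $(a,d)$ entry, use $[E_{ea},E_{cb}]=-\delta_{eb}E_{ca}$. This gives
$$\sum_{e,b,c}(v\delta_{ae}-E_{ea})E_{cb}\,\alpha_{eb}\beta_{cd}=\sum_cE_{ca}(1+\zeta)\beta_{cd},$$
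which cancels the remaining terms of that entry.

For the $(c,d)$ entry, note that $E_{ac}E_{fb}=\delta_{cf}E_{ab}-\delta_{ab}E_{fc}$ on $X^{\mathfrak n}$, and that $\sum E_{ab}\alpha_{ab}=v\zeta-m$. The entry therefore equals
$$\sum_f\big[(m-v\zeta)\delta_{cf}+\zeta E_{fc}+(1+\zeta)(v\delta_{cf}-E_{fc})\big]\beta_{fd}=\sum_f\big[(v+m)\delta_{cf}-E_{fc}\big]\beta_{fd}=\delta_{cd}.$$
This proves (4).

Next, $E_{cb}^*\in\mathfrak n$ and $E_{cb}-E_{cb}^*\in\mathfrak k$. So (3) gives, for $z\in X^{\mathfrak n}$ and $s\in S$,
$$E_{cb}z\otimes s\equiv-z\otimes\sum_kx_{ck}\partial_{bk}\,s.\tag{5}$$
Generators from $V_1\otimes W$ anticommute with those from $V_2\otimes W$. Hence
$$-\sum_kx_{ck}\partial_{bk}\,x_{ai}\partial_{dj}=-\delta_{ab}\,x_{ci}\partial_{dj}+\sum_kx_{ai}\partial_{bk}\,x_{ck}\partial_{dj}.$$
Substitute (4) into $T_{ij}(u)$, and apply (5) and this identity to the terms containing $\Omega_{ad}$. The terms containing $\zeta$ cancel, leaving
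$$\sum_k\Big(\delta_{ik}+\sum_{a,b}\alpha_{ab}\otimes x_{ai}\partial_{bk}\Big)\Big(\delta_{kj}+\sum_{c,d}\beta_{cd}\otimes x_{ck}\partial_{dj}\Big).$$
This proves the case $r=2$.

For $r>2$, apply this case to $V_1\perp V'$, where $V'=V_2\perp\dots\perp V_r$, and use induction for $V'$. The two $\rho$-shifts add up. The congruence for $V'$ may be multiplied by $T^{[1]}$, because $T^{[1]}$ commutes with the isometry Lie algebra of $V'$. ∎

**Proposition 2.** There is a natural linear isomorphism as in Theorem A(2), under which $T(u)$ corresponds to $T^{[1]}(u)T^{[2]}(u)$.

*Proof.* We have $\mathfrak g=\mathfrak k+\mathfrak p$ and $\mathfrak k\cap\mathfrak p=\mathfrak k_L$. By the PBW theorem, $X_1\circ X_2$ is isomorphic to $U(\mathfrak k)\otimes_{U(\mathfrak k_L)}(X_1\otimes X_2)$ as a $\mathfrak k$-module. Therefore the natural map
$$(X_1\otimes X_2\otimes S)_{\mathfrak k_L}\to\mathcal F(X_1\circ X_2)$$
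is bijective. By Lemma 1 it intertwines $T^{[1]}T^{[2]}$ with $T$.

It remains to restrict $S$ to $C_1^0\otimes C_2^0$. Suppose one of the spaces $V_k\otimes W$ has even dimension. Multiply the generators of the other space by its normalized volume element. This identifies $C$ with the ordinary tensor product $C_1\otimes C_2$ and does not change $C_1^0$ or $C_2^0$. Hence $S$ restricts to $S_1\otimes S_2$.

If both dimensions are odd, then $C_1^0\otimes C_2^0$ is a matrix algebra. Counting dimensions, $S$ restricts to two copies of $S_1\otimes S_2$. ∎

**Remark 3.** For $r=2$, the subalgebra $\mathfrak k$ enters Lemma 1 only through (5). In the setting of [KN2], the congruence (5) holds modulo $\mathfrak q$, and the same proof gives (1). Equivalently, take the pair $(\mathfrak g\oplus\mathfrak g,\mathfrak g)$, the parabolic $\mathfrak p\oplus\mathfrak p^{\rm op}$, the space $S=\Lambda(V\otimes\mathbb C^n)$, and the modules $X_k\otimes U(\mathfrak g_k)$. Then the isomorphism of Theorem A(2) becomes (1).

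## 4. Proof of Theorem A

By Proposition 2, only part (1) remains. We first prove the RTT relation on some special modules.

### 4.1. A linear solution and its Schur complement

The criterion used in the next lemma is known; see [IKK].

**Lemma 4.** Put $\Phi_{ij}=\sum_ax_{ai}\partial_{aj}$. For every $c\in\mathbb C$, the matrix $1+\Phi/(u-c)$ satisfies the RTT relation on $S_{\mathfrak k}$.

*Proof.* Put $\sigma_{ba}=\sigma(E_{ba}-E_{ba}^*)$. By (3),
$$(\Phi^2)_{ij}=\sum_{a,b}x_{ai}\big(\tfrac N2\delta_{ab}-\sigma_{ba}\big)\partial_{bj}.$$
Since $\sum_a(E_{ba}-E_{ba}^*)e_a=(M-\epsilon)e_b$, we have $\sum_a[\sigma_{ba},x_{ai}]=(M-\epsilon)x_{bi}$. Moving $\sigma_{ba}$ to the left gives $\Phi^2=(\kappa+M)\Phi$ on $S_{\mathfrak k}$. Thus, for $F=\Phi-M/2$, the matrix $F^2-\kappa F$ is scalar on $S_{\mathfrak k}$.

The relations of $\mathfrak a$ read
$$[F_1,F_2]=[\mathsf P-\mathsf Q,F_2],\qquad\mathsf Q(F_1+F_2)=(F_1+F_2)\mathsf Q=0.$$
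Consequently $R(u-v)(u+F_1)(v+F_2)-(v+F_2)(u+F_1)R(u-v)$ equals
$$[F_1,F_2]-[\mathsf P,F_2]+\frac{[\mathsf Q,\,(u-v)F_2-F_2^2]}{u-v-\kappa}=[F_1,F_2]-[\mathsf P-\mathsf Q,F_2]=0.$$
Shifts of $u$ and scalar factors preserve the RTT relation. ∎

**Lemma 5.** The matrix $T(u)$ satisfies the RTT relation on $\mathcal F(\Lambda(V\otimes\mathbb C^l))$ for every $l\ge0$.

*Proof.* We follow the Schur complement calculation of [KN2, §4]. Replace $W$ by $\mathbb C^l\oplus W\oplus(\mathbb C^l)^*$. The spin module becomes $\tilde S=\Lambda(V\otimes\mathbb C^l)\otimes S$, with $\mathfrak k$ acting diagonally. So $\tilde S_{\mathfrak k}$ is the space in the statement.

Put $w=u-l-\frac{M-1}2$. By Lemma 4, the matrix $1+w^{-1}\mathbf x\boldsymbol\partial$ satisfies the RTT relation for $N+2l$ on $\tilde S_{\mathfrak k}$. Here $\mathbf x_{ia}=x_{ai}$ and $\boldsymbol\partial_{aj}=\partial_{aj}$. The Schur complement in (Y4) is
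$$1+w^{-1}\mathbf x_0\boldsymbol\partial_0-w^{-2}\mathbf x_0\boldsymbol\partial_+(1+w^{-1}\mathbf x_+\boldsymbol\partial_+)^{-1}\mathbf x_+\boldsymbol\partial_0=1+\mathbf x_0(w+\boldsymbol\partial_+\mathbf x_+)^{-1}\boldsymbol\partial_0.$$
On $\Lambda(V\otimes\mathbb C^l)$ we have $\boldsymbol\partial_+\mathbf x_+=l-E'$. The entries of this matrix commute with those of $\mathbf x_0$. Hence the Schur complement equals $T(u)$. ∎

### 4.2. Symbols

Filter $A$ by the degree in $U(\mathfrak g)$. The trace form identifies $\operatorname{gr}A$ with the algebra of $C$-valued polynomial functions on $\mathfrak g$. Let $\eta\in A^K$ have degree at most $d$. Write
$$\eta_d\in B:=(\mathbb C[\mathfrak s]\otimes C)^K$$
for the restriction of its degree $d$ symbol to $\mathfrak s=\mathfrak k^\perp$. We will use the following observation.

**(∗)** If $\eta_d=0$, then $\eta$ is congruent modulo $(\mathfrak kA)^K$ to an element of degree less than $d$.

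Indeed, the symbol then lies in the ideal generated by $\mathfrak k$. It is therefore the symbol of an element of $\mathfrak kA$ of degree at most $d$. Average that element over $K$ and subtract it from $\eta$.

### 4.3. The RTT relation in $H$

Clear denominators in the RTT relation for $T(u)$. Let $\eta\in A^K$ be a coefficient of an entry of the difference of the two sides. We prove that $\eta\in\mathfrak kA$ by induction on $M$.

*Base case: $M=1$ if $\epsilon=1$, and $M=2$ if $\epsilon=-1$.* Here $\mathfrak g=\mathfrak k\oplus\mathbb Ch$ with $h=\mathrm{id}_V$. So $\eta$ is congruent modulo $\mathfrak kA$ to a polynomial $f(h)$ with coefficients in $C^K\subset C^0$.

Let $X$ be the $\mathfrak k$-module $S^*$, with $h$ acting by an arbitrary scalar $t$. Since $\mathfrak k$ is $0$ or $\mathfrak{sl}_2$, each simple summand of $X$ is a character twist of a summand of some $\Lambda(V\otimes\mathbb C^l)$. By Lemma 5, $\eta$ acts by zero on $\mathcal F(X)$.

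On the other hand, $\mathcal F(X)\cong\operatorname{End}_{\mathfrak k}S$, and $\eta$ acts there by left multiplication by $f(t)$. The algebra $C^0$ acts faithfully on $S$. Hence $f(t)=0$ for all $t$, and $f=0$.

*Induction step.* We argue as in the proof of injectivity of the Harish-Chandra–Lepowsky map [Le]. Choose $V=V_1\perp V_2$ with both summands nonzero. Take $X_k=U(\mathfrak g_k)$, so that
$$X=X_1\circ X_2\cong U(\mathfrak g)/U(\mathfrak g)\mathfrak n.$$
A product of two solutions of the RTT relation with mutually commuting entries is again a solution. By Proposition 2 and the induction hypothesis, $\eta$ acts by zero on $\mathcal F(X)$.

Suppose that $\eta\notin\mathfrak kA$. Replace $\eta$ by a representative of least degree $d$ modulo $(\mathfrak kA)^K$. Then $\eta_d\ne0$ by (∗).

The space $\mathfrak s_L=\mathfrak s\cap\mathfrak l$ contains a Cartan subspace of $\mathfrak s$. To obtain one, refine $V_1\perp V_2$ into orthogonal lines or symplectic planes, and take the operators that are scalar on each. The $K$-conjugates of a Cartan subspace are dense in $\mathfrak s$ [KR]. Since $\eta_d$ is equivariant, its restriction to $\mathfrak s_L$ is nonzero. Its values lie in $C^0$, because $-1\in K$. Choose $s\in S$ with $\eta_d|_{\mathfrak s_L}\,s\ne0$.

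Now $\mathfrak g=\mathfrak k\oplus\mathfrak s_L\oplus\mathfrak n$ and $(\mathfrak k+\mathfrak n)^\perp=\mathfrak s_L$. The PBW theorem therefore gives
$$\operatorname{gr}\mathcal F(X)=\operatorname{Sym}\big(\mathfrak g/(\mathfrak k+\mathfrak n)\big)\otimes S=\mathbb C[\mathfrak s_L]\otimes S.$$
The class of $\eta(1\otimes s)$ has degree $d$ symbol $\eta_d|_{\mathfrak s_L}\,s\neq0$. This is a contradiction. Hence $\mathcal X\to H$ is a homomorphism.

### 4.4. Surjectivity

The coefficient of $u^{-p-1}$ in $T_{ij}(u)$ has degree at most $p$. Its symbol in $B$ is the function
$$f_{ij}^p(y)=\sum_{a,b}(y^p)_{ab}\,x_{ai}\partial_{bj},\qquad y\in\mathfrak s.$$
By (∗) and induction on the degree, it suffices to show that these homogeneous elements generate $B$.

Since $y^p$ is self-adjoint, (3) gives $\sum_if_{ii}^p(y)=\frac N2\operatorname{tr}y^p$. So the traces of powers of $y$ lie in the subalgebra generated.

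Now filter $C$ by Clifford degree, with associated graded algebra $\Lambda(V\otimes W)$. By Weyl's first fundamental theorem for $O(V)$ and $Sp(V)$, the space $(\mathbb C[\mathfrak s]\otimes\Lambda(V\otimes W))^K$ is spanned by complete contractions of the $V$-indices. Since $y=y^*$, each contraction is, up to sign, a product of factors of two kinds:
$$\operatorname{tr}y^p\qquad\text{and}\qquad\sum_{a,b}(y^p)_{ab}\,x_{ai}\wedge\partial_{bj}.$$
These are leading terms of elements already obtained. Induction on the Clifford degree completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

**Part (1).** We treat a Levi subgroup $L$, since $r=1$ gives $G_M$. Exactness holds because $\tilde K_L$ is reductive.

Put $A'=U(\mathfrak l)\otimes\operatorname{End}S$. By (S), its $\tilde K_L$-invariants lie in $U(\mathfrak l)\otimes C^0$, where $K_1\times\dots\times K_r$ acts naturally. Invariance under each $-1\in K_k$ forces even parity in each $C_k$. Hence
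$$(A')^{\tilde K_L}=A_1^{K_1}\otimes\dots\otimes A_r^{K_r}.$$
By Theorem A(1), this algebra and $\mathcal X^{\otimes r}$ have the same image in $\operatorname{End}\Gamma_L(Z)$.

We now use the averaging argument of Harish-Chandra and Lepowsky–McCollum [LM]. Let $\mathcal N\subset(Z\otimes S)^{\tilde K_L}$ be a submodule. The space $A'\mathcal N$ is stable under $U(\mathfrak l)$, $\operatorname{End}S$ and $\tilde K_L$. So it equals $Z'\otimes S$ for a Harish-Chandra submodule $Z'\subset Z$. Averaging gives
$$\Gamma_L(Z')=(A'\mathcal N)^{\tilde K_L}=(A')^{\tilde K_L}\mathcal N=\mathcal N.$$
In particular, simple modules go to simple modules or zero.

Let $Z_1$ and $Z_2$ be non-isomorphic simple modules. The only submodules of $Z_1\oplus Z_2$ are $0$, $Z_1$, $Z_2$ and the whole module. The graph of an isomorphism $\Gamma_L(Z_1)\to\Gamma_L(Z_2)\ne0$ would be a submodule coming from none of them. So no such isomorphism exists.

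**Part (2).** Put $I=\operatorname{Ind}Z$. We use three standard facts [KV, Chapter XI]:

- The contragredient of $I$ is $I^\vee=\operatorname{Ind}Z^\vee$.
- Evaluation at the identity is a $(\mathfrak p,\tilde K_L)$-map $I^\vee\to Z^\vee\otimes\mathbb C_\rho$, where $\mathfrak n$ acts by zero on the target.
- By Frobenius reciprocity, evaluation induces a bijection $(I^\vee\otimes S^*)^{\tilde K}\to(Z^\vee\otimes S^*)^{\tilde K_L}$.

Let $\hat I\supset I$ be the full linear dual of $I^\vee$. The transpose of evaluation is an $\mathfrak l$-map $Z\to\hat I^{\mathfrak n}\otimes\mathbb C_\rho$.

Pairing with $(I^\vee\otimes S^*)^{\tilde K}=\Gamma(I)^*$ gives a map $\hat I\otimes S\to\Gamma(I)$. This map kills $\mathfrak k(\hat I\otimes S)$ and commutes with $A^K$.

Composing the two, we obtain a map $\Gamma_L(Z)\to\Gamma(I)$. It is bijective, being the transpose of the Frobenius bijection. By Lemma 1 applied to $\hat I$, it intertwines $T^{[1]}\cdots T^{[r]}$ with $T$.

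In types C and D we have $S=S_1\otimes\dots\otimes S_r$, compatibly with the groups $K_k$ and the algebras $C_k^0$. This gives the last assertion. ∎

## 6. Proof of Theorem C

**Lemma 6.** The module $\Gamma(D_p(a))$ is zero for $p<0$ and one-dimensional for $p=0$. For $1\le p\le n$ it is the fundamental module with $P_p(u)=u-a$, except that $P_n(u)=u-a+\frac12$ in type B.

*Proof.* Suppose first that $M=1$. Then $T_{ij}(u)=\delta_{ij}+x_{1i}\partial_{1j}/(u-a)$. In type B, $\Gamma(D_n(a))$ is all of $S$. In type D, $\Gamma(D_p(a))$ is the part of $S$ of degree congruent to $p$ modulo $2$.

In both cases the highest vector is $x_{11}\cdots x_{1p}$. For $i\le n$, the operator $x_{1i}\partial_{1i}$ acts on it by $1$ if $i\le p$, and by $0$ otherwise. Also $x_{1i'}\partial_{1i'}=1-x_{1i}\partial_{1i}$ for all $i$. The assertion now follows from (Y2).

Suppose next that $M=2$. The $\mathfrak a$-weights of $S$ form the set $\{0,\pm1\}^n$. A weight space with exactly $q$ zero coordinates is $V^{\otimes q}$ as a $\mathfrak k$-module, tensored with $\Sigma$ in type B. Its largest $\mathfrak k$-weight is $q$, or $q+\frac12$ in type B.

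Comparing with the $\tilde K$-types of $D_p(a)$, this weight space contributes nothing to $\Gamma(D_p(a))$ if $q<n-p$. It contributes a nonzero space if $q=n-p$.

Thus $\Gamma(D_p(a))=0$ for $p<0$. For $p\ge0$ the module is nonzero, hence simple by Theorem B. The weight $(1^p,0^{n-p})$ is dominant and has maximal length among its weights, so it is the highest weight. For $p=0$ the module is therefore one-dimensional. For $p\ge1$ it is fundamental, with $P_p(u)=u-c$ for some $c$.

To find $c$, put $Q_c(u)=(u-c)(u-c+\kappa-p)$. By (Y2) and (2),
$$\lambda_1(u)/\lambda_{1'}(u)=Q_c(u+1)/Q_c(u).$$
The highest vector has degree $2$ in $V\otimes w_1$. It is therefore killed by all $x_{b1}$ and all $\partial_{b1'}$. So $\lambda_{1'}=1$, and $\lambda_1$ is the value of the central series $1+\operatorname{tr}\Omega(u)$.

Formula (4) does not involve the form on $V$. Apply it to a highest vector for $\mathfrak{gl}_2$ with infinitesimal character $\{a_1,a_2\}$. It shows that the value of $1+\operatorname{tr}\Omega(u)$ at this infinitesimal character is
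$$\frac{(u-a_1+1)(u-a_2+1)}{(u-a_1)(u-a_2)}.$$
For $D_p(a)$ this equals $Q_a(u+1)/Q_a(u)$. Hence $Q_c=Q_a$, and $c=a$. ∎

**Proof of C(1).** By Lemma 6, any list of fundamental modules has the form $\Gamma(D^1),\dots,\Gamma(D^r)$, where each $D^k$ is some $D_p(a)$. We need an essentially discrete series $Z$ of the corresponding Levi subgroup with $\Gamma_L(Z)=\bigotimes\Gamma(D^k)$. In types C and D, take $Z=\bigotimes D^k$.

In type B the Levi subgroup is not a direct product, so we argue as follows. For a block of size $2$, let $D^{k,+}$ be the holomorphic half of $D^k$. Then $D^k$ is induced from $D^{k,+}$, a module of the identity component. For a block of size $1$, let $D^{k,+}$ be the underlying $\mathfrak{gl}_1$-module. In both cases $\Gamma(D^k)=\mathcal F(D^{k,+})$.

The $\mathfrak k_L$-weights of $Z^+=\bigotimes D^{k,+}$ differ from those of $S$ by integers. So $Z^+$ is an essentially discrete series of the identity component $L^0$. Let $Z'$ be induced from it to $L$. Then
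$$\Gamma_L(Z')=(Z^+\otimes S)_{\mathfrak k_L}.$$
By the proof of Proposition 2, $S$ restricts to a nonzero multiple of $\bigotimes S_k$. Hence $\Gamma_L(Z')$ is a nonzero multiple of the simple $\mathcal X^{\otimes r}$-module $\bigotimes\Gamma(D^k)$. By Theorem B(1), some simple constituent $Z$ of $Z'$ has exactly this module as its image. Its restriction to $L^0$ is a sum of conjugates of $Z^+$, so $Z$ is an essentially discrete series.

In all types put $I=\operatorname{Ind}Z$. By Theorem B(2), $\Gamma(I)$ is the given tensor product. Apply $\Gamma$ to a composition series of $I$. Theorem B(1) then gives the statements about factors and multiplicities over $\mathcal X$. They also hold over $\mathcal Y$, because the centre of $\mathcal X$ acts on $\Gamma(I)$ by scalars.

Finally, by (Y3), every nontrivial simple module is a factor of such a tensor product. The trivial module is $\Gamma(D_0(a))$. ∎

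**Proof of C(2).** If $\mathfrak m$ is not allowed, then $\Gamma(I(\mathfrak m))=0$ by Lemma 6 and Theorem B(2). Hence $\Gamma(J(\mathfrak m))=0$.

Fix $M$ and an infinitesimal character. Let $\mathcal A$ be the finite set of allowed multisets with this character.

The map $\mathfrak m\mapsto P_{\mathfrak m}$ is injective on $\mathcal A$. Indeed, $P_{\mathfrak m}$ determines the members with $p\ge1$. The rest of the infinitesimal character is the union of the pairs $\{a,a-\kappa\}$ coming from the members $D_0(a)$. These pairs are recovered by repeatedly choosing an entry of largest real part.

Let $\mathfrak m\in\mathcal A$. By (Y3), $\mathcal L(P_{\mathfrak m})$ is a composition factor of $\Gamma(I(\mathfrak m))$. So
$$\mathcal L(P_{\mathfrak m})\cong\Gamma(J(\varphi\mathfrak m))$$
for some $\varphi\mathfrak m\le\mathfrak m$. By the first paragraph, $\varphi\mathfrak m\in\mathcal A$. By the second, $\varphi$ is injective.

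A permutation $\varphi$ of a finite partially ordered set with $\varphi\mathfrak m\le\mathfrak m$ for all $\mathfrak m$ is the identity. ∎

## 7. Proof of Theorem D

We use two published results. Here Drinfeld polynomials are normalized as in [GTL].

- Hernandez [He]: let $q$ not be a root of unity. A tensor product $S_1\otimes\dots\otimes S_r$ of finite-dimensional simple modules over the quantum loop algebra $U_q(L\mathfrak a)$ is simple if and only if $S_i\otimes S_j$ is simple for all $i<j$.
- Gautam and Toledano Laredo [GTL]: let $\hbar\notin\mathbb Q$ and $q=e^{\pi i\hbar}$. Let $\Pi\subset\mathbb C$ satisfy $(\Pi-\Pi)\cap\mathbb Z=\{0\}$ and $\Pi\pm\hbar/2\subset\Pi$. A simple $Y_\hbar(\mathfrak a)$-module with Drinfeld roots $a\in\Pi$ has the same dimension as the simple $U_q(L\mathfrak a)$-module with roots $e^{2\pi ia}$.

We first transfer Hernandez's criterion to $\mathcal Y$. For either algebra, $\bigotimes\mathcal L(P^{(i)})$ is simple exactly when
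$$\dim\mathcal L\Big(\prod_iP^{(i)}\Big)=\prod_i\dim\mathcal L(P^{(i)}).$$
Let $\Xi$ be the countable additive group generated by $\frac12$ and all the roots involved. Choose $\hbar\notin\mathbb Q$ with $\hbar\Xi\cap\mathbb Z=\{0\}$. The rescaling isomorphism $\mathcal Y\cong Y_\hbar(\mathfrak a)$ multiplies roots by $\hbar$. Taking $\Pi=\hbar\Xi$, all the relevant dimensions agree for the two algebras. So the criterion holds for $\mathcal Y$.

Now take type D if $\mathbb D=\mathbb R$, and type C if $\mathbb D=\mathbb H$. As a $K$-module, $S=\Lambda(V)^{\otimes n}$ contains $V^{\otimes j}$ for every $j\le n$. Every simple $K$-module occurs in some $V^{\otimes j}$. Hence each simple Harish-Chandra module has nonzero image under $\Gamma$ for all large $n$.

Choose $n$ so large that this holds for all composition factors of the modules $\pi_i$, $\pi_i\times\pi_j$ and $\pi_1\times\dots\times\pi_r$. By Theorem B(1) and (Y1), each of these modules has the same length as its image over $\mathcal Y$. By Theorem B(2), the images are the corresponding tensor products of the simple modules $\Gamma(\pi_i)$. The criterion for $\mathcal Y$ now proves Theorem D. ∎
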